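\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[utf8]{inputenc}
\usepackage[letterpaper]{geometry}
\usepackage{tikz}
\usepackage{hyperref}
\hypersetup{colorlinks, citecolor=blue, linkcolor=red}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{question}[thm]{Question}

\newcommand{\define}{\emph}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbC}{\mathbb{C}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Fix}{Fix}

\newcommand{\halfbump}{%
\fill[black!15] (c0)--(c1)--(u1)--cycle;
\fill[black!15] (c1)--(c3)--(b)--cycle;
\fill[black!15] (c3)--(c4)--(g44)--cycle;
\draw (c0)--(t0)--(t5)--(c4);
\draw (u1)--(c1)--(a)--(u1) (c1)--(b)--(c3) (c2)--(b)--(a) (b)--(g33)--(c3)--(g44);
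\draw (g00)--(g11)--(g22)--(g33)--(g44) (g22)--(a)--(u2)--(g11)--(a);
\draw (g00)--(g40) (g11)--(g41) (g22)--(g42) (g33)--(g43);
\draw (g11)--(g10) (g22)--(g20) (g33)--(g30);
\draw (g00)--(t1)--(g10)--(t2)--(g20)--(t3)--(g30)--(t4)--(g40);
\draw[very thick] (c0)--(c1)--(c3)--(c4);
\foreach \n/\l in {c0/c_0,c1/c_1,c2/c_2,c3/c_3,c4/c_4} \node[below] at (\n) {\scriptsize$\l$};
\foreach \n/\l in {u1/u_1,u2/u_2,g00/d_0} \node[left] at (\n) {\scriptsize$\l$};
\foreach \n/\l in {t0/t_0,t5/t_5} \node[above] at (\n) {\scriptsize$\l$};
\node[right] at (g44) {\scriptsize$d_4$};
\foreach \n/\l in {a/a,b/b,g11/d_1,g22/d_2,g33/d_3} \node[fill=white,inner sep=1pt] at (\n) {\scriptsize$\l$};
}

\title[On finite extensions of biautomatic groups]{On finite extensions of biautomatic groups, incompletable commensurations, and a distorted centralizer}
\author{Claude}
\date{Autonomous unpublished manuscript}

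\begin{document}

\begin{abstract}
A group with an automatic subgroup of finite index is automatic. Epstein, Cannon, Holt, Levy, Paterson and Thurston asked whether the same is true for biautomatic groups. We show that it is not. We construct a finite nonpositively curved $2$-complex whose fundamental group is biautomatic and has an automorphism of order two with a distorted fixed subgroup. The corresponding overgroup of index two is not even semihyperbolic. A torsion-free example follows. The automorphism induces incompletable commensurations between hexagonal crystallographic groups on the flats of the complex, and it acts as the reflection in a snowflake curve.
\end{abstract}
\maketitle

\section{Introduction}

A basic theorem about automatic groups says that automaticity passes both to subgroups and to overgroups of finite index \cite[Theorem 4.1.4]{ECH}. Many of the algebraic applications of the theory, such as the solution of the conjugacy problem and the description of centralizers in \cite{GS}, need the two-sided notion of a biautomatic structure. Biautomaticity passes to subgroups of finite index. The other direction was left open in 1992.

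\begin{question}[{\cite[Open Question 4.1.5]{ECH}}]\label{qu:main}
If a group has a biautomatic subgroup of finite index, must it be biautomatic?
\end{question}

The answer is positive when the subgroup is hyperbolic or abelian. In the appendix to \cite{Tou}, where the question is recorded as open, Minasyan proves that fundamental groups of tame commensurating graphs of hyperbolic or virtually abelian groups are biautomatic. He does so by embedding them with finite index in direct products. In the negative direction, Leary and Minasyan \cite{LM} and Hughes and Valiunas \cite{HV} constructed nonpositively curved groups that are not biautomatic, but these do not come with biautomatic subgroups of finite index. Being Helly \cite{Hoda} and being hierarchically hyperbolic \cite{PeSp} can both be lost in a finite extension. The examples showing this are crystallographic groups, and so are biautomatic.

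Our example has a feature in common with examples of Touikan \cite{Tou}. A \define{commensuration} is a pair of finite index embeddings $G_1\hookleftarrow H\hookrightarrow G_2$. A \define{completion} of it is a pair of finite index embeddings of $G_1$ and $G_2$ in one group that agree on $H$. Touikan determines when a completion exists. His simplest incompletable examples come from two finite groups that act on $\bbZ^2$ and together generate an infinite group \cite[Proposition 4.3]{Tou}. Each action gives $\bbZ^2$ a crystallographic geometry, and no geometry is compatible with both.

Crystallographic geometry is also a source of biautomatic structures. We build a $2$-complex $K$ out of flat tori that carry the geometry of the triangular lattice, and this geometry makes $\pi_1(K)$ biautomatic. The complex has an involution $\sigma$ that is affine on each torus. On many tori the given geometry and its image under $\sigma$ form an incompletable commensuration. One such torus does no harm, since virtually abelian groups are biautomatic. However, these tori allow the fixed set of $\sigma$ to bend inside a flat region, and we make it bend at every scale. The result is the following.

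\begin{mainthm}\label{thm:fixed}
There are a finite nonpositively curved piecewise Euclidean $2$-complex $K$ and an automorphism $\alpha$ of order two of $N=\pi_1(K)$ such that
\begin{enumerate}[\upshape(1)]
\item $N$ is systolic, and hence biautomatic;
\item the fixed subgroup $\Fix(\alpha)$ is free of finite rank and is distorted in $N$.
\end{enumerate}
\end{mainthm}

Here a finitely generated subgroup is \define{distorted} if its inclusion is not a quasi-isometric embedding. Centralizers are never distorted in a biautomatic group \cite{GS}, nor in the larger class of semihyperbolic groups of Alonso and Bridson \cite{AB}. This gives our main result.

\begin{mainthm}\label{thm:main}
The group $N\rtimes_\alpha\bbZ/2$ and the torsion-free group $N\rtimes_\alpha\bbZ$ each have a biautomatic subgroup of index two. Neither group is biautomatic, or even semihyperbolic.
\end{mainthm}

\begin{quote}
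\emph{So Question \ref{qu:main} has a negative answer.}
\end{quote}

Theorem \ref{thm:main} also shows that semihyperbolicity does not pass to overgroups of finite index, which as far as we know was open as well. Both groups are automatic, by the theorem quoted at the start, and both are virtually CAT(0).

Several ideas in the proof have a history. That a snowflake curve is the fixed set of a bi-Lipschitz reflection of the plane goes back to Ahlfors \cite{Ahl}. Snowflake diagrams were brought into group theory by Brady and Bridson \cite{BrBr}, and into subgroups of CAT(0) groups by Brady and Forester \cite{BF}. Replacing each triangle of a complex by a torus, so that all dilates of the complex appear in the universal cover, is modelled on Bestvina--Brady groups \cite{BB,DL}. Leary and Nucinkis \cite{LN} used those groups to show that centralizers of finite subgroups can behave badly in a finite extension. Automatic structures on $2$-complexes of crystallographic type were first studied by Gersten and Short \cite{GS2}, and our passage to a systolic complex is in the spirit of Przytycki and Schwer \cite{PrSc}.

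The proof is elementary and rests on one explicit picture, Figure \ref{fig:bump}. Apart from standard facts about nonpositive curvature \cite{BH} and biautomatic groups, it uses two outside results: Smith's fixed point theorem, and the biautomaticity of systolic groups \cite{JS}. Touikan's theorem enters through Proposition \ref{prop:incompletable}, which describes a feature of the construction but is not needed to verify it.

\section{Centralizers, mirror tilings and commensurations}\label{sec:mirror}

Let $G$ be a group with a finite symmetric generating set $S$ and word metric $d$. For a word $w$ let $w(t)\in G$ be the value of its prefix of length $t$, or of the whole word if $t\geq|w|$. The group $G$ is \define{semihyperbolic} if there are uniformly quasi-geodesic words $w_g$ representing the elements $g\in G$, and a constant $A$, such that
\begin{equation}\label{eqn:fellow}
d\bigl(x\,w_g(t),\,w_{xgy}(t)\bigr)\leq A\qquad\text{for all } g\in G,\ x,y\in S\cup\{1\},\ t\geq 0.
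\end{equation}
Biautomatic groups are semihyperbolic \cite{AB}. The only obstruction we use is the following lemma from \cite{GS,AB}. We recall its short proof.

\begin{lem}\label{lem:centralizer}
In a semihyperbolic group $G$, the centralizer $C$ of any element $s$ is finitely generated and undistorted.
\end{lem}
\begin{proof}
Let $g\in C$. Since $sgs^{-1}=g$, repeated use of \eqref{eqn:fellow} shows that $w_g(t)^{-1}s\,w_g(t)$ has length at most $A|s|$ for all $t$. Only finitely many conjugates of $s$ are this short. Write each of them as $k^{-1}sk$, and let $B$ bound the lengths of the chosen elements $k$. For each $t$ one of the elements $w_g(t)k^{-1}$ lies in $C$, so $w_g(t)$ is within $B$ of $C$. Hence $g$ is a product of at most $|w_g|$ elements of $C$ of length at most $2B+1$. Finally, $|w_g|$ is bounded linearly in $d(1,g)$.
\end{proof}

We now fix our plane geometry. We write $[x,y]$ for the point $\sqrt3\,x+iy$ of $\bbC$. Slopes, and rectangles written as products of intervals, refer to these coordinates. Lengths and angles are Euclidean. The \define{admissible} slopes are
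\begin{equation}\label{eqn:slopes}
0,\quad 1,\quad 3,\quad \infty,\quad -3,\quad -1,
\end{equation}
which correspond to the directions $0^\circ,30^\circ,\dots,150^\circ$. Let $\Lambda$ be the triangular lattice generated by $[0,1]$ and $[\frac12,\frac12]$. Its symmetry group is $W=\Lambda\rtimes D_6$, where $|D_6|=12$. The mirrors of $W$ are the lines of admissible slope through points of $\Lambda$. We put
\[
\zeta=1+e^{i\pi/3}=\sqrt3\,e^{i\pi/6},
\]
and note that $\zeta\Lambda\subset\Lambda$ and that $\zeta^8/81$ is a sixth root of unity.

A \define{tile} is a triangle or a rectangle whose vertices have rational coordinates, whose sides have admissible slopes, and which has no obtuse angle. A triangle with admissible sides is obtuse exactly when its three slopes are cyclically consecutive in \eqref{eqn:slopes}. All tilings are finite and edge-to-edge: two tiles that meet do so in a common vertex or a common side.

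\begin{defn}
A \define{mirror tiling} of $R=[0,a]\times[-b,b]$ consists of a tiling of $R$, a simple edge path $\gamma$ that crosses $R$ from the point $[0,0]$ to the point $[a,0]$, and a homeomorphism $\sigma\colon R\to R$ of order two, such that
\begin{itemize}
\item $\sigma$ maps each tile affinely onto a tile;
\item $\sigma$ fixes $\gamma$ pointwise and exchanges its two sides;
\item on $\partial R$, the map $\sigma$ is the reflection $[x,y]\mapsto[x,-y]$.
\end{itemize}
We call $\gamma$ the \define{spine}.
\end{defn}

After scaling we may assume that all vertices lie in $\Lambda$. The side vectors of a tile $\tau$ then generate a subgroup $L_\tau$ of finite index in $\Lambda$. The linear part of $\sigma|_\tau$ maps $L_\tau$ onto $L_{\sigma\tau}$, so we obtain a commensuration
\begin{equation}\label{eqn:comm}
W\hookleftarrow L_\tau\xrightarrow{\ \cong\ }L_{\sigma\tau}\hookrightarrow W.
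\end{equation}

\begin{prop}\label{prop:incompletable}
If \eqref{eqn:comm} has a completion, then $\sigma|_\tau$ is a similarity. Consequently, if the spine is not straight, then \eqref{eqn:comm} is incompletable for some tile $\tau$.
\end{prop}
\begin{proof}
Suppose there is a completion. By \cite[Theorem 1]{Tou}, some finite index subgroup $L\leq L_\tau$ is normal in both copies of $W$, and their conjugation actions generate a finite subgroup of $\mathrm{Out}(L)=\mathrm{GL}(L)$. This finite group preserves an inner product on $L\otimes\bbR$. An inner product invariant under $D_6$ is unique up to scale. So the Euclidean inner product and its pullback by $\sigma|_\tau$ are proportional.

If $\sigma$ is a similarity on every tile, then the ratio is the same on adjacent tiles, and it is $1$ along $\partial R$. Then $\sigma$ is the Euclidean reflection of $R$, and the spine is straight.
\end{proof}

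\section{A self-similar mirror tiling with a long spine}\label{sec:tiling}

We need a spine that is longer than the width of the rectangle. We also need $\sigma$ to be an honest reflection near the spine, so that the construction can be repeated there. The incompletable commensurations must therefore be kept away from the spine.

The \define{horizontal steps} of a mirror tiling are the differences between the $x$-coordinates of consecutive vertices on the top side. The \define{vertical steps} are the differences between the $y$-coordinates of consecutive vertices on the upper half of the left side, listed upwards. In all our tilings the right side has the same steps as the left.

\begin{lem}\label{lem:bump}
There is a mirror tiling of $[0,10]\times[-12,12]$ with the following properties.
\begin{enumerate}[\upshape(1)]
\item The horizontal steps all equal $1$, and the vertical steps are $(1,4,4,3)$.
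\item The spine has four edges of slope $0$ and length $\sqrt3$, and four edges of slope $\pm1$ and length $3$.
\item Each edge of the spine is the longer leg of two right triangles of the tiling, and on their union $\sigma$ is the Euclidean reflection in that edge.
\end{enumerate}
\end{lem}

\begin{figure}[htb]
\centering
\begin{tikzpicture}[x=0.866cm,y=0.5cm]
\begin{scope}
\foreach \n/\x/\y in {c0/0/0,c1/1/0,c2/2.5/1.5,c3/4/3,c4/5/3,u1/0/1,u2/0/5,a/1/4,b/2/3,g00/0/9,g11/1/8,g22/2/7,g33/3/6,g44/5/4,g10/1/9,g20/2/9,g30/3/9,g40/5/9,g41/5/8,g42/5/7,g43/5/6,t0/0/12,t1/1/12,t2/2/12,t3/3/12,t4/4/12,t5/5/12} \coordinate (\n) at (\x,\y);
\halfbump
\node at (2.5,-4.6) {$\mathcal T^+$};
\end{scope}
\begin{scope}[xshift=6.6cm]
\foreach \n/\x/\y in {c0/0/0,c1/1/0,c2/2.5/-1.5,c3/4/-3,c4/5/-3,u1/0/1,u2/0/5,a/2/3,b/3/0,g00/0/9,g11/2/7,g22/3/4,g33/4/1,g44/5/-2,g10/2/9,g20/3/9,g30/4/9,g40/5/9,g41/5/7,g42/5/4,g43/5/1,t0/0/12,t1/1/12,t2/2/12,t3/3/12,t4/4/12,t5/5/12} \coordinate (\n) at (\x,\y);
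\halfbump
\node at (2.5,-4.6) {$\mathcal T^-$};
\end{scope}
\end{tikzpicture}
\caption{Two tilings with the same combinatorics. Corresponding shaded tiles are congruent. The two thick paths are mirror images.}
\label{fig:bump}
\end{figure}

\begin{proof}
We describe two tilings $\mathcal T^+$ and $\mathcal T^-$ with the same labelled vertices and the same tiles; see Figure \ref{fig:bump}. In both of them
\[
c_0=[0,0],\quad c_1=[1,0],\quad u_1=[0,1],\quad u_2=[0,5],\quad t_i=[i,12]\ \ (0\leq i\leq5).
\]
The remaining vertices are $c_2,c_3,c_4,a,b$ and $g_{ij}=[x_i,y_j]$ for $0\leq j\leq i\leq 4$, where
\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{c|ccccccc}
 & c_2 & c_3 & c_4 & a & b & (x_0,\dots,x_4) & (y_0,\dots,y_4)\\ \hline
\mathcal T^+ & [\frac52,\frac32] & [4,3] & [5,3] & [1,4] & [2,3] & (0,1,2,3,5) & (9,8,7,6,4)\\
\mathcal T^- & [\frac52,-\frac32] & [4,-3] & [5,-3] & [2,3] & [3,0] & (0,2,3,4,5) & (9,7,4,1,-2)
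\end{array}
\]
Put $d_i=g_{ii}$. There are thirteen tiles below the path $d_0d_1d_2d_3d_4$. We list them with the slopes of their sides.
\[
\begin{array}{l|ll@{\qquad}l|ll}
 & \mathcal T^+ & \mathcal T^- & & \mathcal T^+ & \mathcal T^-\\ \hline
c_0c_1u_1 & 0,-1,\infty & 0,-1,\infty & c_3d_4d_3 & 1,-1,-3 & 1,-3,\infty\\
c_1c_2b & 1,-3,3 & -1,3,0 & bd_3d_2a & 3,-1,3,-1 & 1,-3,1,-3\\
c_2c_3b & 1,0,-3 & -1,-3,3 & u_1au_2 & 3,-1,\infty & 1,-1,\infty\\
c_3c_4d_4 & 0,\infty,1 & 0,\infty,1 & u_2ad_1 & -1,\infty,3 & -1,\infty,1\\
c_1au_1 & \infty,3,-1 & 3,1,-1 & u_2d_1d_0 & 3,-1,\infty & 1,-1,\infty\\
c_1ba & 3,-1,\infty & 0,-3,3 & ad_2d_1 & 3,-1,\infty & 1,-3,\infty\\
c_3d_3b & -3,3,0 & \infty,1,-3 & & &
\end{array}
\]
No triple is cyclically consecutive in \eqref{eqn:slopes}, and $bd_3d_2a$ is a rectangle in both tilings.

Between the path $d_0\cdots d_4$ and the line $y=9$ are the four triangles $d_jd_{j+1}g_{j+1,j}$ and the six rectangles $[x_i,x_{i+1}]\times[y_{j+1},y_j]$ with $0\leq j<i\leq3$. These triangles are right-angled, with hypotenuse of slope $-1$ or $-3$. Between $y=9$ and $y=12$ are the nine triangles cut out by the path
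\[
g_{00}\,t_1\,g_{10}\,t_2\,g_{20}\,t_3\,g_{30}\,t_4\,g_{40}.
\]
Each has slopes $\{0,3,-3\}$ or $\{0,\infty,\pm3\}$. So $\mathcal T^+$ and $\mathcal T^-$ are tilings.

In both tilings the same vertices lie on the line $x=5$. Double each tiling across this line. We get tilings of the parts of $[0,10]\times[-12,12]$ that lie above a path $\gamma$ and above its mirror image $\bar\gamma$, respectively. Matching labels gives a homeomorphism $\phi$ from the first region to the second that is affine on tiles. It is the identity on the left, top and right sides, and it is complex conjugation on $\gamma$. Tile the region below $\gamma$ by the complex conjugate of the second tiling. Let $\sigma$ be $z\mapsto\overline{\phi(z)}$ above $\gamma$, and the inverse of this map below $\gamma$.

This is a mirror tiling, and (1) and (2) can be read off from the coordinates. The first four triangles in the list have the same side lengths in $\mathcal T^+$ as in $\mathcal T^-$, and each has its longer leg on the spine. This gives (3).
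\end{proof}

Next we adjust the boundary. The following moves enlarge a mirror tiling by attaching new tiles symmetrically about the real axis. On the new tiles $\sigma$ is the reflection, and the spine is extended along the axis. Let $w>0$ be rational.

\begin{itemize}
\item[($V_w$)] Take a box $[0,w]\times[0,2w]$ with a marked point at height $w$ on one vertical side, or a box $[0,w]\times[0,4w]$ with a marked point at height $w$ or $3w$ on one vertical side. Joining the marked point to the two opposite corners cuts the box into three tiles. Attach a column of such boxes and of plain rectangles to the left and right sides of the tiling. This adds a horizontal step $w$ at each end. In the list of vertical steps it performs, at any disjoint set of places, replacements
\[
(2w)\leftrightarrow(w,w),\qquad (4w)\leftrightarrow(w,3w),\qquad (4w)\leftrightarrow(3w,w).
\]
\item[($H_w$)] Joining $[w,w]$ to $[w,0]$ and to the four corners cuts the box $[0,2w]\times[0,4w]$ into five tiles. Suppose that the horizontal steps all equal $w$ and are even in number. Attach a row of these boxes to the top, and its mirror image to the bottom. This merges the horizontal steps in pairs and adds a vertical step $4w$.
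\end{itemize}

We say that the boundary has \define{type} $(p,q;w)$ if there are $p$ horizontal steps and $q$ vertical steps, all equal to $w$. To \define{$s$-subdivide} a tiling is to cut each tile into $s^2$ similar tiles by lines parallel to its sides. This commutes with affine maps, so it turns a mirror tiling into a mirror tiling.

\begin{lem}\label{lem:coarsen}
Let $s$ be a power of $2$. The $s$-subdivision of a mirror tiling with boundary of type $(p,q;w)$ can be enlarged to a mirror tiling with boundary of type $(p+8,q+4;w)$.
\end{lem}
\begin{proof}
Consider a boundary of type $(2p',2q';v)$. Apply $V_v$ to merge the vertical steps in pairs, and apply $V_v$ again with plain rectangles only. Then apply $H_v$, and finally $V_{2v}$ to halve the new vertical step $4v$. The result has type $(p'+4,q'+2;2v)$.

The $s$-subdivision has type $(sp,sq;w/s)$. Adding plain rectangles gives type $(sp+8,sq+4;w/s)$. The procedure above takes $(2^jp+8,2^jq+4;v)$ to $(2^{j-1}p+8,2^{j-1}q+4;2v)$ for $j\geq1$. Apply it $\log_2s$ times.
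\end{proof}

\begin{prop}\label{prop:holes}
There are a power $\lambda>1$ of $16$, a mirror tiling of a rectangle $R$, and finitely many pairwise disjoint closed rectangles in the interior of $R$, called \define{holes}, with the following properties.
\begin{enumerate}[\upshape(1)]
\item Each hole is a $\sigma$-invariant union of tiles, and every tile that meets a hole is a triangle.
\item For each hole $H$ there is an orientation-preserving similarity $\psi_H\colon R\to H$. It maps the vertices of $\partial R$ bijectively to those of $\partial H$, commutes with $\sigma$ on $\partial R$, and maps $R\cap\bbR$ onto $H\cap\gamma$.
\item The linear part of $\psi_H$ is either $1/\lambda$, or $u\zeta/\lambda$ with $u^6=1$. We call $H$ \define{level} or \define{slanted} accordingly. Both kinds occur.
\item The sum $\kappa$ of the ratios of the similarities $\psi_H$ is greater than $1$.
\end{enumerate}
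\end{prop}
\begin{proof}
Place $30$ copies of the tiling of Lemma \ref{lem:bump} side by side. Two moves $V_1$ change the vertical steps by
\[
(1,4,4,3)\to(1,3,1,3,1,3)\to(4,4,4),
\]
and leave $304$ horizontal steps equal to $1$. The moves $H_1$ and $V_2$ then give a boundary of type $(154,8;2)$. Let $\lambda$ be a large power of $16$ and put $s=\lambda/2$. Apply Lemma \ref{lem:coarsen} to get a mirror tiling of a rectangle $R$ with boundary of type $(162,12;2)$.

The $30$ copies contain $120$ spine edges of length $\sqrt3$ and $120$ of length $3$. Consider the pair of triangles adjacent to one of these edges. It has been $s$-subdivided. A similarity identifies it with the region
\[
\{[x,y]: x\geq0,\ |y|\leq s-x\}.
\]
Under this identification $\sigma$ is the reflection in the real axis, and the tiling is the integer grid with each cell cut by a diagonal. As holes we take the blocks
\[
[163i+1,\,163(i+1)]\times[-12,12],\qquad 0\leq i<m=\left\lfloor\frac{s-13}{163}\right\rfloor .
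\]
They are disjoint and lie in the interior of the region, which gives (1). Each block has boundary of type $(162,12;1)$, which gives (2).

For a spine edge of slope $0$, a cell of the grid has width $\sqrt3/s$, whereas a horizontal edge of $\partial R$ has length $2\sqrt3$. So $\psi_H$ can be taken with linear part $1/\lambda$. For a spine edge of slope $\pm1$, the cells are $\sqrt3$ times larger and are turned through $\pm30^\circ$. This gives (3). Finally,
\[
\kappa=\frac{120\,m\,(1+\sqrt3)}{\lambda}\longrightarrow\frac{60(1+\sqrt3)}{163}>1\qquad\text{as }\lambda\to\infty,
\]
so (4) holds for large $\lambda$.
\end{proof}

We fix such a tiling, scaled so that its vertices lie in $\Lambda$.

\section{A biautomatic group from a self-similar tiling}\label{sec:complex}

Filling each hole with a small copy of $R$, again and again, turns the spine into a snowflake curve. We want one compact complex whose universal cover contains dilates of all the finite stages of this process.

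Let $P$ be a union of tiles in a tiling with vertices in $\Lambda$. Extend each edge $e$ of $P$ to a circle $C_e$ of length $5|e|$. For each tile $\tau$ let $T_\tau=\bbC/5L_\tau$. The tile embeds in this torus, and its sides extend to embedded closed geodesics, which are copies of the circles $C_e$. Two of these geodesics meet only at a common vertex of the two sides. Indeed, in suitable affine coordinates on $(\bbR/5\bbZ)^2$ they are $\{\xi=0\},\{\eta=0\},\{\xi+\eta=1\}$ for a triangle, and $\{\xi=0\},\{\xi=1\},\{\eta=0\},\{\eta=1\}$ for a rectangle.

Let $K(P)$ be the complex obtained by gluing the tori $T_\tau$ along the circles $C_e$. We call the vertices of $P$ the \define{corners} of $K(P)$. For a closed polygonal path $\partial$ we write $K(\partial)$ for the corresponding necklace of circles. If $\sigma$ preserves $P$, then it extends to an involution of $K(P)$ that maps $T_\tau$ affinely onto $T_{\sigma\tau}$.

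For a positive integer $n\equiv1\pmod5$ there is a \define{dilation}
\[
f_n\colon P\to K(P),\qquad f_n(z)=v+n(z-v)\in T_\tau\quad\text{for }z\in\tau,
\]
where $v$ is a vertex of $\tau$. The choice of $v$ does not matter, since $(n-1)L_\tau\subset5L_\tau$. So $f_n$ is well defined and fixes the corners. It multiplies the lengths of paths by $n$. Similarly, for $d\equiv1\pmod5$ there is a \define{wrapping map} $K(d\cdot\partial)\to K(\partial)$. It sends each corner to the corresponding corner, and it maps each circle to the corresponding circle by a direction-preserving local isometry of degree $d$.

We now construct $K$ in three steps.

\subsection*{Eight copies}
The slanted holes are turned through $\pm30^\circ$, which is not a symmetry of $\Lambda$. To deal with this, take disjoint copies $R_r=\zeta^rR$ for $0\leq r\leq7$, each with its tiling, involution and holes. Let $P_r$ be $R_r$ with the interiors of its holes removed. Each hole $H$ of $R_r$ is the image of some $R_{r(H)}$ under a similarity, again written $\psi_H$, with linear part $\rho_Hu$, where $u^6=1$ and
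\[
(r(H),\rho_H)=
\begin{cases}
(r,\ 1/\lambda)&\text{if $H$ is level},\\
(r+1,\ 1/\lambda)&\text{if $H$ is slanted and }r<7,\\
(0,\ 81/\lambda)&\text{if $H$ is slanted and }r=7.
\end{cases}
\]
Note that $\lambda\equiv81\equiv1\pmod5$.

\subsection*{A double cover}
The process of filling holes has to stop at the smallest scale, and the complex must detect when this happens. It will do so by parity. Let $c\colon P_r\to[0,1]$ be the function that is affine on tiles, equals $1$ at the vertices of the holes, and equals $0$ at all other vertices. It exists by Proposition \ref{prop:holes}(1). Extending it affinely over each torus gives a $\sigma$-invariant map $c\colon K(P_r)\to\bbR/5\bbZ$. Let
\[
\widehat K_r=\{(z,t)\in K(P_r)\times\bbR/10\bbZ\ :\ t\equiv c(z)\bmod 5\}.
\]
This is a double cover of $K(P_r)$, with involution $\sigma(z,t)=(\sigma z,t)$. The necklace $K(\partial R_r)$ has two lifts, at $t=0$ and $t=5$. The necklace $K(\partial H)$ of a hole has two lifts, at $t=1$ and $t=6$. We have $c(f_n(z))\equiv n\,c(z)\bmod5$, so $f_n$ lifts to
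\[
\hat f_n\colon P_r\to\widehat K_r,\qquad \hat f_n(z)=(f_n(z),\,n\,c(z)).
\]
This map sends $\partial R_r$ to the lift at $t=0$. It sends $\partial H$ to the lift at $t=1$ if $n$ is odd, and to the lift at $t=6$ if $n$ is even.

\subsection*{Gluing}
Let $\Theta_r=K(\lambda^{-1}\partial R_r)$. Take the disjoint union of the $\widehat K_r$, the $\Theta_r$, and the complexes $K(H)$ for all holes $H$ of all the $R_r$. Make the following identifications.
\begin{enumerate}[(a)]
\item Attach the lift of $K(\partial R_r)$ at $t=0$ to $\Theta_r$ by the wrapping map of degree $\lambda$.
\item Attach the lift of $K(\partial H)$ at $t=6$ to $\Theta_{r(H)}$ by the wrapping map of degree $\lambda\rho_H\in\{1,81\}$, matching corners by means of $\psi_H$.
\item Identify the lift of $K(\partial H)$ at $t=1$ with $K(\partial H)\subset K(H)$.
\end{enumerate}
These identifications commute with $\sigma$. Let $v_0$ be the lift at $t=0$ of the left endpoint of the spine of $R_0$, and let $K$ be the connected component of $v_0$ in the resulting space. Then $\sigma$ is an involution of $K$ that fixes $v_0$. It is not an isometry. We continue to speak of the circles and corners of $K$.

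The mirrors of $W$ cut $\bbC$ into triangles with angles $30^\circ$, $90^\circ$ and $60^\circ$. The vertices at these angles are, respectively, the \define{lattice points}, the \define{midpoints} and the \define{centres} of the triangular lattice. This triangulation descends to each $T_\tau$ and lifts to $\widehat K_r$. The polygon $\lambda^{-1}\partial R_r$ is a translate of the boundary of a level hole, so $\Theta_r$ is subdivided in the same way. The maps in (a)--(c) are local isometries on circles, they send lattice points to lattice points, and they change directions only by sixth roots of unity. So they respect the subdivisions. Thus $K$ is a finite piecewise Euclidean complex made of such triangles, and every corner of $K$ is a lattice point.

To compute links we need one more notion. Let $\Gamma$ be a finite metric graph without loops whose edges have length at most $\pi/2$. Its \define{double} $\Gamma^\pm$ has two vertices $x^+,x^-$ for each vertex $x$ of $\Gamma$. For each edge $xy$ of length $\theta$ it has edges $x^+y^+$ and $x^-y^-$ of length $\theta$, and edges $x^+y^-$ and $x^-y^+$ of length $\pi-\theta$. The link of a corner in $K(P)$ is the double of its link in $P$. The next lemma is the reason that tiles may not have obtuse angles.

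\begin{lem}\label{lem:double}
If every cycle in $\Gamma$ has length at least $2\pi$, then the same holds in $\Gamma^\pm$.
\end{lem}
\begin{proof}
Let $Z$ be an embedded cycle in $\Gamma^\pm$. Each edge of $Z$ is at least as long as its image in $\Gamma$. So we are done if the image of $Z$ contains a cycle. Otherwise the image is a tree. If it is a single edge, then $Z$ consists of the four edges above it and has length $2\pi$. If not, the tree has two leaves on different edges. Above a leaf $y$ with edge $xy$, the cycle $Z$ contains a path $x^+y^{+}x^-$ or $x^+y^{-}x^-$, which has length $\pi$. The two leaves give two such paths with no edge in common.
\end{proof}

By a \define{theta graph} we mean a union of two or more arcs of length $\pi$ with common endpoints, called its poles.

\begin{prop}\label{prop:npc}
The complex $K$ is nonpositively curved. The link of every point that is not a corner is a theta graph.
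\end{prop}
\begin{proof}
A point that is not a corner lies on at most one circle, so its link is a theta graph. By the link condition \cite[II.5.5--5.6]{BH}, it remains to show that the link of a corner $v$ has no cycle shorter than $2\pi$.

If $v$ lies in no $\Theta_r$, then its link is the double of the link of a vertex in some $P_r$ or $R_r$. The latter is an arc or a circle of length $2\pi$, so Lemma \ref{lem:double} applies.

Now let $v\in\Theta_r$, with incident edges $e$ and $f$. Let $\beta\in\{\pi/2,\pi\}$ be the interior angle of $R_r$ at the corresponding vertex. The link of $v$ is the double of a graph $\Gamma$ made up of the following pieces.
\begin{itemize}
\item The corner attached to $v$ in (a) contributes one arc from $e$ to $f$, of length $\beta$.
\item Each corner attached to $v$ in (b) contributes an arc from $e$ to $f$, of length $2\pi-\beta$.
\item Every other preimage of $v$ under a wrapping map is an ordinary point of a circle. It contributes two arcs of length $\pi$ from $e^+$ to $e^-$, or from $f^+$ to $f^-$. These form the double of a pendant edge of length $\pi/2$ at $e$ or at $f$.
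\end{itemize}
A cycle in $\Gamma$ consists of two arcs from $e$ to $f$. Its length is $2\pi$ or $4\pi-2\beta\geq2\pi$. So Lemma \ref{lem:double} applies again.
\end{proof}

Let $N=\pi_1(K,v_0)$ and let $X$ be the universal cover of $K$. Then $X$ is a CAT(0) simplicial complex.

A simplicial complex is \define{systolic} if it is connected and simply connected, and the link of every vertex is a flag complex with no induced cycle of length $4$ or $5$. A group is systolic if it acts simplicially, properly and cocompactly on such a complex. Januszkiewicz and \'Swi\k{a}tkowski proved that systolic groups are biautomatic \cite[Theorem 13.1]{JS}.

\begin{prop}\label{prop:systolic}
The group $N$ is systolic, and hence biautomatic.
\end{prop}
\begin{proof}
Midpoints and centres are not corners, so their links are theta graphs. At a midpoint, the poles are two lattice points or two centres, and each arc has two edges. At a centre, the poles are a lattice point and a midpoint, and each arc has three edges. Hence:
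\begin{enumerate}[(i)]
\item in the link of a midpoint, every lattice point is adjacent to every centre;
\item in the link of a centre, any two lattice points are adjacent to a common midpoint.
\end{enumerate}
Let $\Delta$ be the simplicial complex whose vertices are the lattice points of $X$, in which a set of vertices spans a simplex when they are all adjacent in $X$ to one centre. It is connected and locally finite, and $N$ acts on it properly and cocompactly.

Send each lattice point of $X$ to itself, and each other vertex to an adjacent lattice point. By (i) this defines a simplicial map $X\to\Delta$. An edge $xy$ of $\Delta$ is homotopic, relative to its endpoints, to the image of a path $x\,z\,y$ through a centre $z$. So the map is surjective on fundamental groups, and $\Delta$ is simply connected.

Fix a lattice point $x$, and let $y$ be a neighbour of $x$ in $\Delta$. By (ii) there is a midpoint $m(y)$ adjacent to both $x$ and $y$. It is unique, because the path $x\,m(y)\,y$ makes an angle $\pi$ at $m(y)$ and so is the geodesic from $x$ to $y$. By (i) and (ii), a centre $z$ adjacent to $x$ is adjacent to $y$ if and only if $m(y)z$ is an edge of $\lk_X(x)$. Therefore vertices $y_1,\dots,y_k$ span a simplex of $\lk_\Delta(x)$ if and only if $m(y_1),\dots,m(y_k)$ have a common neighbour in $\lk_X(x)$. The graph $\lk_X(x)$ is bipartite and its edges have length $\pi/6$, so it has no cycle with fewer than $12$ edges.

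Suppose that some midpoints of $\lk_X(x)$ pairwise have common neighbours. There are no cycles with $4$ or $6$ edges, so they all have one common neighbour. Thus $\lk_\Delta(x)$ is flag.

Suppose that $y_1,\dots,y_k$ is an induced cycle in $\lk_\Delta(x)$ with $k\in\{4,5\}$. Then $m(y_i)\neq m(y_{i+1})$, since otherwise $y_{i-1}$ would be adjacent to $y_{i+1}$. Choose a common neighbour $z_i$ of $m(y_i)$ and $m(y_{i+1})$. The closed path $m(y_1)\,z_1\cdots m(y_k)\,z_k$ has at most $10$ edges, so it backtracks. Hence $z_{i-1}=z_i$ for some $i$. Then $y_{i-1}$ is adjacent to $y_{i+1}$, which is a contradiction.
\end{proof}

\section{The fixed subgroup is distorted}\label{sec:distortion}

Choose a lift $\tilde v_0\in X$ of $v_0$, and let $\tilde\sigma$ be the lift of $\sigma$ that fixes $\tilde v_0$. It has order two and normalizes the deck group $N$. Let $\alpha$ be the automorphism $g\mapsto\tilde\sigma g\tilde\sigma$ of $N$, and let $T\subset X$ be the fixed set of $\tilde\sigma$.

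\begin{lem}\label{lem:tree}
The set $T$ is a locally finite tree, on which $\Fix(\alpha)$ acts freely and cocompactly.
\end{lem}
\begin{proof}
The circles and corners cut $K$ into polygonal cells, which $\sigma$ permutes. No tile is preserved by $\sigma$, and an edge is preserved only if it lies on a spine. So $\sigma$ preserves no $2$-cell, and it fixes pointwise every $1$-cell that it preserves. The same is then true of $\tilde\sigma$, and $T$ is a locally finite graph.

Smith's theorem \cite[Theorem VII.10.5]{Brown} says that if an involution acts in this cellular way on a finite-dimensional mod $2$ acyclic complex, then its fixed set is mod $2$ acyclic. Since $X$ is contractible, $T$ is a tree.

The group $\Fix(\alpha)$ commutes with $\tilde\sigma$, so it preserves $T$, and it acts freely. Suppose that $g\in N$ and that $x$ and $gx$ both lie in $T$. Then $\alpha(g)x=\tilde\sigma g\tilde\sigma x=gx$, so $\alpha(g)=g$. Hence $T/\Fix(\alpha)$ embeds in $K$ and is a finite graph.
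\end{proof}

Let $w_r$ be the distance between the endpoints of the spine of $R_r$. In the next proposition $K$ may be read as the whole glued space, before a component is chosen.

\begin{prop}\label{prop:snowflake}
Let $n=\lambda^k81^l$ with $k,l\geq0$, and let $0\leq r\leq7$. There are a map $F_{r,n}\colon R_r\to K$ and a polygonal arc $\gamma_{r,n}\subset R_r$ joining the endpoints of the spine, such that:
\begin{enumerate}[\upshape(1)]
\item on $P_r$, the map $F_{r,n}$ agrees with $\hat f_n$ and the arc agrees with the spine;
\item $F_{r,n}$ multiplies the lengths of paths by $n$;
\item $F_{r,n}$ maps $\gamma_{r,n}$ to an edge path without backtracking that is fixed pointwise by $\sigma$;
\item $\gamma_{r,n}$ has length at least $\kappa^kw_r$.
\end{enumerate}
\end{prop}
\begin{proof}
We use induction on $k$. Since $n\equiv1\pmod 5$, condition (1) defines $F_{r,n}$ on $P_r$, and it remains to fill the holes.

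If $k=0$, then $n$ is odd, so $\hat f_n$ sends each $\partial H$ to the lift at $t=1$. By the identification (c), we may extend it over $H$ by $f_n\colon H\to K(H)$. Take $\gamma_{r,n}$ to be the spine. Consecutive edges of the spine map to different circles, so there is no backtracking. The other conditions are immediate.

If $k\geq1$, then $n$ is even, so $\hat f_n$ sends each $\partial H$ to the lift at $t=6$. The number $n'=\rho_Hn$ equals $\lambda^{k-1}81^l$ or $\lambda^{k-1}81^{l+1}$. On $H$ put
\[
F_{r,n}=F_{r(H),n'}\circ\psi_H^{-1}.
\]
We check that the two definitions agree on an edge $\psi_H(e)$ of $\partial H$. By (a) and (b), both send it into the circle of $\Theta_{r(H)}$ that corresponds to $e$. Both paths start at the same corner and run in the same direction at constant speed. Their lengths are $n|\psi_H(e)|$ and $n'|e|$, which are equal. So $F_{r,n}$ is well defined, and (2) holds.

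Let $\gamma_{r,n}$ be obtained from the spine by replacing its segment in each hole $H$ with the arc $\psi_H(\gamma_{r(H),n'})$. Its image is fixed by $\sigma$. Backtracking could occur only at a point of some $\partial H$. There the two directions of the path are interior vertices of two different arcs of the graph $\Gamma$ in the proof of Proposition \ref{prop:npc}, one from (a) and one from (b). So they are distinct, and (3) holds.

By induction, the part of $\gamma_{r,n}$ in $H$ has length at least $\kappa^{k-1}\rho_Hw_{r(H)}$. The numbers $\rho_Hw_{r(H)}$ are the lengths of the segments in which the spine crosses the holes. Their sum is $\kappa w_r$, by Proposition \ref{prop:holes}. This gives (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fixed}]
Propositions \ref{prop:npc} and \ref{prop:systolic} show that $K$ is nonpositively curved and that (1) holds. By Lemma \ref{lem:tree}, $\Fix(\alpha)$ is free of finite rank, and its orbit map to $T$ is a quasi-isometry for the path metric $d_T$. The orbit map from $N$ to $X$ is also a quasi-isometry. So it is enough to show that the inclusion $(T,d_T)\to X$ is not a quasi-isometric embedding.

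Let $n=\lambda^k$. Since $R_0$ is simply connected, $F_{0,n}$ lifts to a map $R_0\to X$ that sends the left endpoint of the spine to $\tilde v_0$. Let $x_k$ be the image of the right endpoint. The straight segment between the two endpoints gives
\[
d_X(\tilde v_0,x_k)\leq\lambda^kw_0.
\]
The image of $\gamma_{0,n}$ in $X$ starts at $\tilde v_0$ and covers a path fixed by $\sigma$, so it lies in $T$. It does not backtrack and $T$ is a tree, so it is a geodesic of $T$. Hence
\[
d_T(\tilde v_0,x_k)\geq\kappa^k\lambda^kw_0.
\]
Since $\kappa>1$, the subgroup $\Fix(\alpha)$ is distorted. In particular it is not all of $N$, so $\alpha$ has order exactly two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $G=N\rtimes_\alpha\langle s\rangle$, where $s$ has order two or infinite order. The subgroup $G'=N\times\langle s^2\rangle$ has index two. It is isomorphic to $N$ or to $N\times\bbZ$, so it is biautomatic, because direct products of biautomatic groups are biautomatic \cite[\S4.1]{ECH}. The group $N$ is torsion-free, since $K$ is a finite aspherical complex. So $G$ is torsion-free when $s$ has infinite order.

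The centralizer of $s$ in $G$ is $\Fix(\alpha)\times\langle s\rangle$. It meets $G'$ in $\Fix(\alpha)\times\langle s^2\rangle$, which is distorted in $G'$ by Theorem \ref{thm:fixed}. Distortion is unaffected by passing to subgroups of finite index, so the centralizer of $s$ is distorted in $G$. By Lemma \ref{lem:centralizer}, $G$ is not semihyperbolic, and hence it is not biautomatic.
\end{proof}

Lemma \ref{lem:bump} relies on triangles whose shapes change under $\sigma$. With rectangles alone the spine could not bend. This suggests the following.

\begin{question}
If a group has a subgroup of finite index that acts properly and cocompactly on a CAT(0) cube complex, must it be biautomatic?
\end{question}

\end{document}
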